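\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\DD{\mathbb{D}}
\def\Fbar{\overline{\mathbb{F}}_q}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\mm{\mathbf{m}}
\newcommand{\sfr}{\mathrm{sf}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Factorization Statistics in Linear Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be any affine space of monic degree $N$ polynomials over $\FF_q$ with $\dim A\geq\varepsilon N$. When the characteristic is large in terms of $\varepsilon$, we show that the M\"obius function has power-saving cancellation on $A$, unless a large part of $A$ is a fixed polynomial times elements of a proper subfield of $\FF_q(t)$. Nothing is assumed about the distribution of $A$ in residue classes. The theorem extends to correlations along arbitrary $\FF_q$-linear maps and to linear systems on curves of large genus. We also reduce the count of primes in such families to sums over small divisors. Applications include the factorization of canonical divisors and the number of polynomials which are irreducible together with their first few derivatives.
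\end{abstract}

\maketitle

\section{Introduction}

Fix a finite field $\FF_q$ of characteristic $p$, and impose some linear conditions on the coefficients of a monic polynomial of degree $N$. How does a random solution factor?

With no conditions there is an exact answer. Church, Ellenberg, and Farb \cite{CEF} and Hyde \cite{Hyde1} express the first moment of every factorization statistic in terms of characters of $S_N$, and Hyde \cite{Hyde2} gives an analog as the number of variables tends to infinity. For an affine subspace $A$ of small dimension, the known answers either let $q\to\infty$ or require $A$ to be of a special kind, such as an interval or a progression.

The basic test case is the M\"obius function $\mu$, which is the sign character on squarefree polynomials up to a factor $(-1)^N$. It can fail to cancel. If $g$ is monic of degree $N/2$ with $g(0)=1$, then the discriminant of $g(t^2)$ is a fixed constant times a square. Hence $\mu$ is constant on the squarefree elements of an affine space of dimension $N/2-1$. Our first result says that composition with a rational function is the only source of bias.

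\begin{thm}[Inverse theorem]
\label{thm inverse}
For every $\varepsilon>0$ there are $\delta,c_0>0$ such that the following holds whenever $p,N\geq c_0$. If $A$ is an affine space of monic degree $N$ polynomials over $\FF_q$ and $\dim A\geq\varepsilon N$, then
\[
\Big|\sum_{f\in A}\mu(f)\Big|\leq \frac{4}{\varepsilon}\max_{h,\phi}\big|A\cap h\,\FF_q(\phi)\big|+q^{-\delta N}|A|,
\]
where $h$ runs over $\FF_q[t]$ and $\phi$ runs over rational functions of degree at least $2$.
\end{thm}

The field may be a fixed prime field. Some condition on $p$ is necessary: the statement is false for odd $p\leq 1/\varepsilon$ (see Section \ref{sec examples}).

\subsection{Correlations in linear systems}

We work in the following setting. Let $C=C_1\sqcup\cdots\sqcup C_k$, where $C_j$ is a smooth projective geometrically connected curve over $\FF_q$ of genus $g_j\leq N$. Let $\cL$ be a line bundle on $C$ of degree $N_j\in[0,N]$ on $C_j$, and let $A\subseteq H^0(C,\cL)$ be an affine subspace. Write its elements as $s=(s_1,\ldots,s_k)$. The \emph{rank} of $A$ on $C_j$ is the dimension of its image in $H^0(C_j,\cL)$. Set $\mu(s_j)=\mu(\dv s_j)$ and $\mu(0)=0$.

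\begin{defn}
A \emph{relation from $C_i$ to $C_j$} is a pair $\rho=(\Gamma,h)$, defined over an algebraically closed extension of $\FF_q$. Here $\Gamma\subset C_i\times C_j$ is an irreducible curve which dominates both factors and is not the diagonal if $i=j$, and $h$ is a nonzero rational map $\mathrm{pr}_1^*\cL\to\mathrm{pr}_2^*\cL$ of line bundles on $\Gamma$. A section $s$ \emph{satisfies} $\rho$ if
\[
s(z)=h(x,z)\,s(x)\qquad\text{on }\Gamma .
\]
Let $A_\rho$ be the set of $s\in A$ satisfying $\rho$.
\end{defn}

\begin{thm}
\label{thm chowla}
For every $k\geq1$ and $\varepsilon>0$ there are $\delta,c_0>0$ such that, if $p,N\geq c_0$ and $A$ has rank at least $\varepsilon N$ on $C_1$, then
\[
\Big|\sum_{s\in A}\mu(s_1)\cdots\mu(s_k)\Big|\leq \frac{4k}{\varepsilon}\max_\rho|A_\rho|+q^{-\delta N}|A|,
\]
where $\rho$ runs over relations from $C_1$ to any $C_j$.
\end{thm}

Taking every $C_j=\PP^1$, this bounds $\sum_f\mu(T_1f)\cdots\mu(T_kf)$ for maps $T_j$ which are merely affine over $\FF_q$. They may differentiate, substitute, or permute coefficients. The translations $T_jf=f+h_j$ give Chowla's conjecture in large characteristic. Here is a consequence in large genus.

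\begin{cor}
\label{cor canonical}
There are absolute constants $\delta,c_0>0$ with the following property. If $p,g\geq c_0$ and $C/\FF_q$ is a curve of genus $g$ which is not a double cover of another curve, then
\[
\Big|\sum_{\omega\in H^0(C,\Omega^1)}\mu(\omega)\Big|\leq q^{(1-\delta)g}.
\]
\end{cor}

\subsection{First moments and primes}

Let $A^\sfr$ be the set of $s\in A$ with every $s_j\neq0$ and $\dv s$ reduced. Let $\pi(A)$ be the number of $s\in A^{\sfr}$ for which every $\dv s_j$ is a single closed point. Define
\[
\chi_m(s_j)=(-1)^m\sum_{\substack{D\leq \dv s_j\\ \deg D=m}}\mu(D),
\qquad
\Lambda_M(s_j)=-\sum_{\substack{D\leq \dv s_j\\ \deg D\leq M}}\mu(D)\deg D .
\]
On squarefree sections, $\chi_m$ is the character of the $m$th exterior power of the permutation representation. For $M\geq N$, $\Lambda_M$ is the von Mangoldt function.

\begin{defn}
The space $A$ is \emph{$(\varepsilon,\eta)$-nondegenerate} if it has rank at least $\varepsilon N$ on each $C_j$ and, over every algebraically closed extension of $\FF_q$, each of the following subspaces of $A$ is empty or has codimension at least $\eta N$:
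\begin{enumerate}
\item the sections satisfying a given relation;
\item the sections vanishing at $\lceil\varepsilon N/2\rceil$ given distinct points of one $C_j$.
\end{enumerate}
\end{defn}

\begin{thm}
\label{thm moments}
For all $k,\varepsilon,\eta$ there are $\delta,c_0>0$ such that, if $p,N\geq c_0$ and $A$ is $(\varepsilon,\eta)$-nondegenerate, then
\begin{enumerate}
\item $\displaystyle\Big|\sum_{s\in A^\sfr}\prod_j\chi_{m_j}(s_j)\Big|\leq q^{-\delta N}|A|$ whenever some $m_j>\varepsilon N$;
\item $\displaystyle\Big|N_1\cdots N_k\,\pi(A)-\sum_{s\in A^\sfr}\prod_j\Lambda_{\varepsilon N}(s_j)\Big|\leq q^{-\delta N}|A|$.
\end{enumerate}
\end{thm}

So a nondegenerate family has no parity barrier: its divisors of small degree determine its number of primes. We do not evaluate the truncated sum in general, but we can when small sets of points impose independent conditions.

\begin{thm}
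\label{thm primes}
For all $k,\varepsilon$ there are $\delta,c_0>0$ such that the following holds for $p,N\geq c_0$. Let $S$ be a reduced divisor over $\FF_q$ of degree at most $N$ on each $C_j$. Suppose that over $\Fbar$ no element of $A$ vanishes at a point of $S$, and that any $\lfloor\varepsilon N\rfloor$ distinct points outside $S$ impose independent conditions on the direction space of $A$. Then
\[
\pi(A)=\big(1+O(q^{-\delta N})\big)|A|\prod_{j=1}^k\frac{\mathfrak S_j}{N_j},
\qquad
\mathfrak S_j=\frac{(q-1)q^{g_j-1}}{h(C_j)}\prod_{P\in S\cap C_j}\frac{1}{1-q^{-\deg P}},
\]
where $h(C_j)$ is the class number and the implied constant is absolute.
\end{thm}

\begin{cor}
\label{cor primes}
Fix $k$ and $\varepsilon$. For some $\delta>0$ and all sufficiently large $p$, $N$, and $g$:
\begin{enumerate}
\item If $p\nmid N(N-1)\cdots(N-k+2)$, the number of monic $f\in\FF_q[t]$ of degree $N$ with $f,f',\ldots,f^{(k-1)}$ all irreducible is
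\[
\big(1+O(q^{-\delta N})\big)\frac{q^N}{N(N-1)\cdots(N-k+1)}.
\]
\item If $C/\FF_q$ has genus $g$ and geometric gonality at least $\varepsilon g$, the number of canonical divisors on $C$ which are a single closed point is
\[
\big(1+O(q^{-\delta g})\big)\frac{q^{2g-1}}{(2g-2)h(C)}.
\]
\end{enumerate}
\end{cor}

No relation between the sizes of $q$ and $g$ is needed in (2). The main term there is $q$ times the average over divisor classes of that degree, and it is smaller than the error term which the Riemann hypothesis gives.

\subsection{Related work}

Entin \cite{Entin} determined the factorization statistics of hyperplane sections of curves of bounded degree as $q\to\infty$. Our results address the opposite limit, where monodromy alone gives no information. For fixed $q$ and an arbitrary affine subspace, the exponential sum bounds of Bienvenu and L\^e \cite{BL} (see also Porritt \cite{Porritt}) give cancellation of $\mu$ in dimension at least $(\frac34+\varepsilon)N$.

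Much more is known for special subspaces. Sawin treats short intervals \cite{Sawin1} and squarefree progressions \cite{Sawin2}, with savings far larger than our $\delta$. Sawin and Shusterman \cite{SS1,SS2} prove Chowla's conjecture, its polynomial version, and the twin prime asymptotic when $p$ is odd and $q$ exceeds a constant times $p^2$. Gou, Wang, and Xu \cite{GWX} recently obtained the prime pair asymptotic for all large odd $q$, including primes. These arguments use the structure of the family as an interval, a progression, or the values of a polynomial over $\FF_q[t]$. To our knowledge, no earlier result treats arbitrary subspaces of dimension below $N/2$.

Our proof combines Artin vanishing with a local calculation. This strategy is familiar from hyperplane arrangements \cite{CDO} and from \cite{SS2}. The difficulty is that we know nothing about the singularities of the discriminant in an arbitrary linear system. In Section \ref{sec regular} we pass to a subspace and construct a linear space of sections which have many double zeros at generic points and few other singularities. In Section \ref{sec vanishing} we show that the high degree cohomology comes from this space. There each double zero saves one cohomological degree, while the other singularities cost only the number of parameters needed to fix them. Section \ref{sec moments} deduces the theorems. Its Betti number bound uses Katz's method \cite{Katz2}, an estimate of Wan and Zhang \cite{WZ}, and, as in \cite{GWX}, low degree equations for the squarefree locus.

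\section{Regular linear systems}
\label{sec regular}

Let $\kappa\supset\Fbar$ be algebraically closed of infinite transcendence degree. In Sections \ref{sec regular} and \ref{sec vanishing}, points, divisors, and subspaces are taken over $\kappa$. A point of $C$ is \emph{generic} over an algebraically closed subfield $\kappa'$ if it is not in $C(\kappa')$. Fix $k$ and $0<\varepsilon\leq1$, and set
\begin{gather*}
\nu=\frac{4k}{\varepsilon},\qquad \theta=\frac{\varepsilon}{4(k+\nu+1)},\qquad K=\frac{2k}{\theta},\qquad \gamma=\frac1{100K},\qquad K'=\frac{(2+\gamma)K}{\gamma},\\
\alpha=\min\Big(\frac{\theta}{12(2\nu+1)},\frac{\varepsilon}{32K}\Big),\quad \beta=\frac{\alpha}{600(2\nu+1)K'},\quad a=\lfloor\alpha N\rfloor,\quad c=\lfloor\beta N\rfloor.
\end{gather*}
We always assume that $p$ and $N$ are large in terms of $k$ and $\varepsilon$.

\begin{lemma}
\label{lem generic}
Let $U\subseteq H^0(C,\cL)$ be a subspace defined over $\kappa'$, and let $x,z$ each be generic over $\kappa'$.
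\begin{enumerate}
\item If $M\leq p$ and $U$ has rank greater than $M(N/p+1)$ on the component of $x$, then $Mx$ imposes $M$ independent conditions on $U$.
\item If $3x$ and $3z$ each impose three conditions and $U(-2x)=U(-2z)$, then $U(-x)=U(-z)$.
\item If $U$ has rank at least $\varepsilon N/2$ on $C_1$ and $x\in C_1$, then at most $\nu$ points of $C$ have the same image as $x$ in $\PP(U^*)$. At most $\nu-1$ relations from $C_1$ hold on all of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite[Cor. 1.9]{SV}, if $e$ is a vanishing order of $U$ at a generic point and $p\nmid\binom ej$, then so is $j$. If some $j<M$ is not an order, then every order is congruent modulo $p$ to one of $0,\ldots,j-1$. Orders are at most $N$, so there are at most $M(N/p+1)$ of them. But their number is the rank.

(2) Write evaluation near $x$ as a power series $e(t)$ with values in $U^*$. The Gauss map sends $x$ to the plane $\tau=\langle e,e'\rangle$. Its derivative is a nonzero element of $\mathrm{Hom}(\tau,U^*/\tau)$ with kernel $\langle e\rangle$. The points $x$ and $z$ have the same Gauss image, which is a generic, hence smooth, point of the image curve. So the two derivatives are proportional and have the same kernel.

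(3) The image of $C_1$ has degree at least $\varepsilon N/2-1\geq\varepsilon N/4$. Since $\deg\cL\leq kN$, its generic point has at most $\nu$ preimages. A relation $(\Gamma,h)$ holding on $U$ is determined by $\Gamma$. Distinct curves $\Gamma$ pair a general point of $C_1$ with distinct other points of its fiber.
\end{proof}

\begin{lemma}
\label{lem tangent}
Let $Y$ be an affine space of sections defined over $\kappa'$. Let $w\in Y$ have transcendence degree at least $\dim Y-d$ over $\kappa'$. On the components where $w\neq0$, define a divisor $T$ by
\[
T_z=\ord_zw\ \text{ for } z\in C(\kappa'),\qquad T_z=\max(\ord_zw-1,0)\ \text{ otherwise}.
\]
Then $T$ imposes at most $d+kN/p$ conditions on the direction space of $Y$.
\end{lemma}

\begin{proof}
Adjoin to $\kappa'$ the at most $kN/p$ zeros of $w$ of multiplicity at least $p$, and let $\kappa''$ be the algebraic closure. The remaining zeros are separable over $\kappa''(w)$, so every derivation $\partial$ of $\kappa''(w)/\kappa''$ extends to their coordinates. Then $\partial$ lowers the order of $w$ at any zero by at most one, and does not lower it at points of $C(\kappa'')$. The vectors $\partial w$ therefore vanish on $T$. They span a subspace of the direction space of dimension at least $\dim Y-d-kN/p$.
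\end{proof}

Given a subspace $W\subseteq H^0(C,\cL)$, let $C^+$ be the union of the components on which $W\neq0$, and let $B$ be the base divisor of $W$ on $C^+$. For an effective divisor $T$ on $C^+$, let $W(-T)$ consist of the elements which vanish on $T$ \emph{as sections of $\cL(-B)$}. Let $\rk T$ be its codimension in $W$. With $\vee$ and $\wedge$ denoting pointwise maximum and minimum,
\begin{equation}
\label{eqn submodular}
\rk(T\vee T')+\rk(T\wedge T')\leq\rk T+\rk T',
\end{equation}
and equality holds with $\deg$ in place of $\rk$.

\begin{defn}
A subspace $W$ of rank at least $\varepsilon N/2$ on $C_1$ is \emph{regular} if
\begin{enumerate}
\item[(R1)] $W$ has rank greater than $\theta N$ on each component of $C^+$;
\item[(R2)] $\deg T\leq K\rk T$ whenever $\rk T\leq\theta N$;
\item[(R3)] a relation from $C_1$ which holds on a subspace of codimension at most $\theta N$ holds on $W$.
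\end{enumerate}
\end{defn}

\begin{lemma}
\label{lem regular}
A subspace defined over $\FF_q$ of rank at least $\varepsilon N$ on $C_1$ contains a regular subspace defined over $\FF_q$.
\end{lemma}

\begin{proof}
We shrink the subspace by three kinds of steps. Each preserves invariance under $\mathrm{Aut}(\kappa/\FF_q)$, hence the property of being defined over $\FF_q$.

If (R1) fails on a component, pass to the sections vanishing identically there. These steps cost at most $k\theta N$ dimensions in all.

If (R1) holds and (R2) fails, maximize $\deg T-K\rk T$ subject to $\rk T\leq\theta N$. By (R1) such divisors have degree at most $kN$. The maximum is positive, so a maximizer has $\rk T<kN/K=\theta N/2$. As in the construction of a Harder--Narasimhan filtration, \eqref{eqn submodular} shows that there is a unique largest maximizer $T$. Pass to $W(-T)$. This costs less than $\deg T/K$ dimensions and raises $\deg B$ by at least $\deg T$. These steps cost at most $kN/K=\theta N/2$ in all.

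If (R3) fails for a relation, impose its conjugates one at a time. Each new relation costs at most $\theta N$. As long as at most $\nu+1$ relations have been imposed, the total cost of all steps is below $\varepsilon N/2$. Lemma \ref{lem generic} (3) then shows that at most $\nu-1$ are ever imposed. So the process stops, at a regular subspace.
\end{proof}

Fix a regular subspace $W$ defined over $\FF_q$, and let $n=\dim W$. Choose $x_1,\ldots,x_{2a}\in C_1$ algebraically independent over $\Fbar$, and let $\kappa_i$ be the algebraic closure of $\Fbar(x_1,\ldots,x_i)$. Put
\[
L=W(-2x_1-\cdots-2x_a).
\]
By (R1), Lemma \ref{lem generic} (1) applies with any $M\leq2\nu+1$ to every subspace of codimension at most $\theta N/2$ in $W$. In particular $\dim L=n-2a$. The next lemma says that the double zeros at the $x_i$ force almost no unexpected multiple zeros.

\begin{lemma}
\label{lem divisor}
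There is an effective divisor $T^*=T_0+\sum_{i=1}^a(2\Pi_i+\Pi_i')$ on $C^+$, defined over $\kappa_a$, with the following properties.
\begin{enumerate}
\item $T_0$ is defined over $\Fbar$ and $\deg T_0\leq a/100$.
\item The $\Pi_i$ and $\Pi'_i$ are disjoint sets of points, each generic over $\Fbar$. We have $x_i\in\Pi_i$, and all points of $\Pi_i$ have the same image in $\PP(W^*)$.
\item If $T$ imposes at most $3\beta N$ conditions on $L$, then
\[
\sum_z\max(T_z-T^*_z,0)\leq\frac{a}{100(2\nu+1)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $I\subseteq\{1,\ldots,2a\}$, maximize $\deg T-K'\rk T$ over the divisors $T\geq\sum_{i\in I}2x_i$ with $\rk T\leq\theta N$. The maximum is at least $-2K'|I|$. By (R2), every maximizer satisfies
\begin{equation}
\label{eqn rank}
\rk T\leq\frac{2K'}{K'-K}|I|=(2+\gamma)|I|\leq\theta N/2.
\end{equation}
By \eqref{eqn submodular} there is a unique largest maximizer $T_I$, and $T_I\leq T_J$ for $I\subseteq J$. Automorphisms of $\kappa/\Fbar$ which permute the $x_i$ permute the $T_I$ accordingly. Let $T^*=T_{\{1,\ldots,a\}}$. For $T$ as in (3), maximality gives
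\[
\deg(T\vee T^*)-\deg T^*\leq K'\big(\rk(T\vee T^*)-\rk T^*\big)\leq3K'\beta N,
\]
which proves (3).

By uniqueness, each point $z$ of $T^*$ lies in $C(\kappa_a)$. There is a unique smallest set $J(z)$ such that $z$ is algebraic over $\Fbar(x_j:j\in J(z))$. Suppose $|J(z)|\geq2$. Permuting $x_1,\ldots,x_{2a}$ then produces at least $\binom{2a}{|J(z)|}\geq\binom{2a}2>kN$ distinct points of $T_{\{1,\ldots,2a\}}$, which is impossible. Hence $T^*=T_0+\sum_iT(x_i)$, where $T_0$ collects the points with $J(z)=\emptyset$ and $T(x_i)\geq2x_i$ collects those with $J(z)=\{i\}$. The divisors $T(x_i)$ are conjugate over $\Fbar$.

Let $U_i=W(-T_0-\sum_{j<i}T(x_j))$, which is defined over $\kappa_{i-1}$. The divisor $T(x_i)$ imposes at least two conditions on $U_i$. So \eqref{eqn rank} gives $\rk T_0\leq\gamma a$, and (R2) gives (1).

Since $\gamma<1$, there is also an $i$ for which $T(x_i)$ imposes exactly two conditions on $U_i$. Its points are generic over $\kappa_{i-1}$, so they have multiplicity at most $2$ by Lemma \ref{lem generic} (1). Write $T(x_i)=2\Pi_i+\Pi_i'$. If $z\in\Pi_i$ and $z\neq x_i$, then $U_i(-2z)=U_i(-2x_i)$, and so $U_i(-z)=U_i(-x_i)$ by Lemma \ref{lem generic} (2). Thus $U_i$ satisfies a relation whose curve has generic point $(x_i,z)$. By (R3) so does $W$. This proves (2) for this $i$, and for all $i$ by conjugation.
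\end{proof}

Now fix a section $v$ defined over $\Fbar$. Let $w\in L$ be nonzero on each component of $C^+$, and let $E$ be its divisor as a section of $\cL(-B)$. The map to $\PP(W^*)$ is unramified at the points of $\Pi_i$ and sends them to one smooth point of its image. So $E_z\geq2$ for $z\in\Pi_i$.

Call $i$ \emph{good} if $E_z=2$ for all $z\in\Pi_i$. Call $z\in C^+$ \emph{irregular} if it lies in no good $\Pi_i$ and either $E_z\geq2$, or $E_z=1$ and $B_z>0$.

Let $B^\circ$ be the set of $z\in C^+$ with $r_z:=B_z-\ord_zv>0$. At such a point, in a fixed local parameter $t$, write $w/v=t^{r_z}u(t)$ and put
\[
e_z=\ord_t\,(r_zu+tu').
\]

\begin{prop}
\label{prop test}
There is a subspace $L'\subseteq L$ of dimension $c+1$ such that every nonzero $w\in L'$ is nonzero on each component of $C^+$ and satisfies
\[
\sum_{z\text{ irregular}}E_z\leq\frac a{50},\qquad\sum_{z\in B^\circ}e_z\leq\frac a{25}.
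\]
In particular, at least $99a/100$ indices are good for $w$.
\end{prop}

\begin{proof}
Each condition fails on a constructible cone. It suffices to show that these cones have codimension greater than $c$ in $L$, and then to take $L'$ general. For vanishing on a component this follows from (R1).

Let $w$ be a generic point, over $\kappa_a$, of a subvariety of $L$ of codimension at most $c$. Apply Lemma \ref{lem tangent} to $w$ as a section of $\cL(-B)$. The resulting divisor $T$ imposes at most $3\beta N$ conditions on $L$. Put $\xi_z=\max(T_z-T^*_z,0)$. There are three cases.
\begin{itemize}
\item For $z\in C(\Fbar)$ we have $E_z\leq(T_0)_z+\xi_z$.
\item If $i$ is not good, then $\sum_{\Pi_i}E_z=2|\Pi_i|+\sum_{\Pi_i}\xi_z\leq(2\nu+1)\sum_{\Pi_i}\xi_z$.
\item Every other irregular point has $E_z\geq2$ and $\xi_z\geq E_z-1$, so $E_z\leq2\xi_z$.
\end{itemize}
By Lemma \ref{lem divisor} the total is at most $a/50$.

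If the second inequality fails, choose $0\leq e'_z\leq e_z$ with sum $\lceil a/25\rceil$. Write $u=\sum u_jt^j$ at $z$. Then $u_j=0$ for all $j<e'_z$ with $p\nmid r_z+j$. These equations define one of finitely many subspaces of $L$. Suppose that this subspace has codimension at most $c$. The number of omitted pairs $(z,j)$ is at most $\sum(r_z+e'_z)/p\leq2kN/p$. So the divisor $\sum e'_zz$ imposes at most $3\beta N$ conditions on $L$. It is defined over $\Fbar$, so Lemma \ref{lem divisor} bounds its degree by $a/50$, a contradiction.
\end{proof}

\section{Vanishing of cohomology}
\label{sec vanishing}

For $\mm=(m_1,\ldots,m_k)$ put $\Sym^\mm C=\prod_j\Sym^{m_j}C_j$, and define
\[
X_\mm(A)=\{(s,D)\in A\times\Sym^\mm C:\ \text{all } s_j\neq0,\ D\text{ reduced},\ D\leq\dv s\}.
\]
Let $X^\sfr_\mm(A)$ be the open subset where $\dv s$ is reduced. Both are quasi-finite over $A$. Let $\cS$ be the rank one local system given by the sign of the permutation of the points of $D$. Its trace function is $(-1)^{\deg D}\mu(D)$.

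\begin{thm}
\label{thm vanishing}
Let $W$ be regular of dimension $n$ and defined over $\FF_q$, and let $A=v+W$ with $v$ defined over $\Fbar$. Suppose that no relation from $C_1$ holds on all of $A$. Let $b$ be the number of distinct points of $C_1$ at which every element of $A$ vanishes. If $m_1\geq b+\varepsilon N/4$, then for $X=X_\mm(A)$ and for $X=X_\mm^\sfr(A)$,
\[
H^i_c(X,\cS)=0\qquad\text{for } i\geq2n-c.
\]
\end{thm}

Here and below we use a prime $\ell\equiv1\bmod p$. By Nakayama's lemma, the theorem with $\FF_\ell$-coefficients implies it with $\QQ_\ell$-coefficients, so this section uses $\FF_\ell$.

\subsection{Cohomology of tubes}

We compute local cohomology in Berkovich's theory \cite{Ber1}, over the completed algebraic closure of $\kappa((\varpi))$. We use Poincar\'e duality, the K\"unneth formula, and the comparison theorem for compact supports \cite[\S7]{Ber1}, together with two further facts.

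\begin{enumerate}
\item[(F1)] Let $f:Y\to Y'$ be a morphism of Hausdorff analytic spaces. If $H^i_c$ of every geometric fiber, with coefficients in $\cF$, vanishes for $i>d$, then $H^i_c(Y,\cF)=0$ for $i>d+2\dim Y'$.
\item[(F2)] Let $y$ be a closed point of a proper $\kappa$-scheme $Y$, and let $]y[$ be the open subset of $Y^{\mathrm{an}}$ reducing to $y$. For constructible $\cF$ we have $H^i_y(Y,\cF)\cong H^i_c(]y[,\cF)$.
\end{enumerate}

Fact (F1) follows from the Leray spectral sequence, base change, and the bound on cohomological dimension \cite[\S\S5.2--5.3]{Ber1}. For (F2), the nearby cycles of $\cF$ on the constant family are $\cF$ itself \cite[Th.\ finitude, 2.16]{SGA}. So \cite[\S\S4--5]{Ber2} identifies the restriction from $Y$ to $Y\smallsetminus y$ in cohomology with the restriction from $Y^{\mathrm{an}}$ to the complement of $]y[$. Since $Y^{\mathrm{an}}$ is compact, the two long exact sequences give (F2).

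Let $\DD$ be the open unit disc. For a polynomial $P$, let $\cK(P)$ be the rank one sheaf defined by $\sqrt P$, extended by zero at the zeros of $P$.

\begin{lemma}
\label{lem disc}
Over a complete algebraically closed extension of $\kappa((\varpi))$, let $Y$ be the intersection of $\DD^d$ with an affine subspace. Let $y_1,\ldots,y_{d'}$ be among the coordinates, and suppose that each polynomial $P_j$ has a zero of odd order in $\DD$. Then
\[
H^i_c\Big(Y,\bigotimes_{j\leq d'}\cK(P_j(y_j))\Big)=0\qquad\text{for } i>2d-d'.
\]
\end{lemma}

\begin{proof}
Let $l_1=\cdots=l_r=0$ define the subspace, and let $\cL_\psi$ be an Artin--Schreier sheaf. By orthogonality of characters and the projection formula, the group in question is, up to a twist,
\[
H_c^{i+2r}\Big(\mathbb{A}^r\times\DD^d,\ \cL_\psi(\xi_1l_1+\cdots+\xi_rl_r)\otimes\bigotimes_j\cK(P_j(y_j))\Big).
\]
For fixed $\xi$ the sheaf is an external product of sheaves on $\DD$. Each of the first $d'$ factors has rank one and is ramified at a zero of $P_j$, so its $H^2_c$ vanishes by duality. The fiber over $\xi$ thus has no cohomology above degree $2d-d'$. Apply (F1).
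\end{proof}

\subsection{The local calculation}

Compactify $A$ to $\PP^n=\PP(\kappa\oplus W)$, where $(\zeta:w)$ represents the section $s=\zeta v+w$. Let $\overline X$ be the closure of $X$ in $\PP^n\times\Sym^\mm C$, and let $\cF$ be the extension of $\cS$ by zero. With $L'$ as in Proposition \ref{prop test}, put
\[
Z=\{((0:w),D)\in\overline X:\ w\in L',\ D\geq2x_1+\cdots+2x_a\}.
\]

\begin{lemma}
\label{lem local}
For every closed point $y\in Z$ we have $H^i_y(\overline X,\cF)=0$ for $i>2n-a/2$.
\end{lemma}

\begin{proof}
Let $y=((0:w_0),D_0)$. The words good and irregular, and the numbers $E_z$ and $e_z$, refer to $w_0$. By (F2) we must bound the compactly supported cohomology of $\cS$ on $]y[\,\cap X^{\mathrm{an}}$. We fiber this space so that, on each fiber, only the zeros near the good $\Pi_i$ vary nontrivially.

\smallskip
\noindent\emph{Step 1: coordinates.}
Choose $w_*\in W$ defined over $\FF_q$ and nonzero on $C_1$. It vanishes at no point of any $\Pi_i$. For good $i$, a local parameter $t$ on the image curve in $\PP(W^*)$ is a local parameter at each $z\in\Pi_i$. The function $w/w_*$ has the same expansion $g_i(t)$ at all these points. Let $v_z(t)$ be the expansion of $v/w_*$ at $z$. Then
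\begin{equation}
\label{eqn distinct}
v_z(0)\neq v_{x_i}(0)\qquad\text{for } z\in\Pi_i,\ z\neq x_i,
\end{equation}
since otherwise the relation with generic point $(x_i,z)$ would hold on all of $A$.

Put $M_i=2|\Pi_i|+1$. By Lemma \ref{lem generic} (1), the first $M_i$ coefficients of $g_i$, over all good $i$, are independent linear forms on $W$. Choose a linear form $\lambda$ outside their span with $\lambda(w_0)=1$. The tube of $(0:w_0)$ is the $n$-dimensional open polydisc where $|\zeta|<1$, $\lambda(w)=1$, and $w$ reduces to $w_0$.

\smallskip
\noindent\emph{Step 2: the fibration.}
For good $i$ and $z\in\Pi_i$, the series $g_i+\zeta v_z$ has a unique critical point $t_z\in\DD$. Put $Q_i=t\prod_{z\in\Pi_i}(t-t_z)^2$. Map the tube to an affine space by recording:
\begin{enumerate}
\item[(a)] $\zeta$ and, for each good $i$, the $M_i-1$ nonconstant coefficients of the remainder of $g_i$ modulo $Q_i$;
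\item[(b)] for each $z\in B^\circ$, with $w/v=t^{r_z}u$, the Weierstrass polynomial $R_z$ of $r_zu+tu'$, which has degree $e_z$, and the remainder of $u$ modulo $R_z^2$;
\item[(c)] for each irregular $z\notin B^\circ$, the Weierstrass polynomial of $s/t^{B_z}$ at $z$, which has degree $E_z$.
\end{enumerate}
Let $d_1$ be the number of coordinates in (a). By Proposition \ref{prop test}, the number in (b) and (c) is $d_2\leq3a/25+a/50=7a/50$.

The series $g_i$ and its remainder have the same derivative at each $t_z$, and $M_i\geq3$. So the data in (a) determine the $t_z$, hence the $Q_i$. Conversely, once $\zeta$ and $Q_i$ are fixed, any $g_i$ with the prescribed nonconstant coefficients modulo $Q_i$ has these critical points. Therefore (a) cuts out, by affine-linear equations with independent reductions, an open polydisc of dimension $n-d_1$. The constant terms of the remainders are part of a coordinate system on it. Fixing (b) and (c) imposes further affine-linear equations. Here we use that $u\bmod R_z^2$ determines whether $R_z$ divides $r_zu+tu'$.

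Thus a nonempty geometric fiber $Y$ is as in Lemma \ref{lem disc}, with $d=n-d_1$. In particular it is itself an open polydisc. Only fibers with $\zeta\neq0$ meet the image of $X^{\mathrm{an}}$, and we fix one.

\smallskip
\noindent\emph{Step 3: zeros near a good $\Pi_i$.}
Let $y_z=(g_i+\zeta v_z)(t_z)$ be the critical value. Since $p$ is odd, the zeros of $s$ near $z$ form the double cover $\tau^2=-y_z$ of $Y$. On $Y$, each $y_z$ differs by a constant from the constant term of the remainder of $g_i$. So we may use $y_i:=y_{x_i}$ as a coordinate, and $y_z-y_i$ is constant on $Y$.

Moreover $|t_z-t_{x_i}|\leq|\zeta|$ and $|g_i'(t_{x_i})|\leq|\zeta|$, which gives $|g_i(t_z)-g_i(t_{x_i})|\leq|\zeta|^2$. By \eqref{eqn distinct},
\begin{equation}
\label{eqn separate}
|y_z-y_i|=|\zeta|\neq0\qquad\text{for } z\in\Pi_i,\ z\neq x_i.
\end{equation}

\smallskip
\noindent\emph{Step 4: the other zeros.}
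We claim that near every other point $z$, the zero scheme of $s$ is isomorphic over $Y$ to a constant family. Off $C^+$ we have $s=\zeta v$, so this is clear. For irregular $z\notin B^\circ$ it follows from (c). At the remaining points outside $B^\circ$, the zero scheme is empty, a single simple zero, or the fixed divisor $B_zz$.

Let $z\in B^\circ$, and write $r=r_z$ and $R=R_z$, so that $s=v\cdot(\zeta+t^ru)$. We argue as in Tougeron's implicit function theorem \cite{Tougeron}. Choose coordinates $\sigma=(\sigma_1,\sigma_2,\ldots)$ on the polydisc $Y$, let $\cO$ be the ring of integers of the base field, and let $u_1$ be the value of $u$ at $\sigma=0$. By (b), $u=u_1+R^2G$ with $G\in(\sigma)\cO[[\sigma,t]]$, and $ru_1+tu_1'=UR$ with $U$ a unit. Taylor expansion gives
\[
(1+\xi)^ru_1\big(t(1+\xi)\big)=u_1+UR\,\xi+\xi^2H(t,\xi),\qquad H\in\cO[[t,\xi]].
\]
The equation $UF+F^2H(t,RF)=G$ has a solution $F\in(\sigma)\cO[[\sigma,t]]$, by successive approximation. The automorphism $t\mapsto t(1+RF)$ of $Y\times\DD$ then carries $t^ru_1$ to $t^ru$, and multiplies $v$ by a unit. This proves the claim.

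\smallskip
\noindent\emph{Step 5: conclusion.}
A point of $]y[\,\cap X^{\mathrm{an}}$ over $Y$ is a choice, for each $z$, of $(D_0)_z$ distinct zeros of $s$ near $z$. So the direct image with compact supports of $\cS$ on $Y$ is a tensor product of local factors. The factors from Step 4 are constant. For $z$ in a good $\Pi_i$, the factor is
\[
\FF_\ell,\qquad \FF_\ell\oplus\cK(-y_z),\qquad\text{or}\qquad\cK(-y_z),
\]
according as $(D_0)_z$ is $0$, $1$, or $2$. At $z=x_i$ the last case occurs, because $y\in Z$. For $X=X^\sfr_\mm(A)$, either the fiber is empty or we must also remove the loci $y_z=0$, which amounts to tensoring with the sheaves $\cK(y_z^2)$.

By \eqref{eqn separate}, the direct image is therefore a direct sum of sheaves $\bigotimes_{i\text{ good}}\cK(P_i(y_i))$, where each $P_i$ has a zero of odd order at $0$. By Lemma \ref{lem disc} and (F1), the cohomology vanishes above degree
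\[
2(d_1+d_2)+2(n-d_1)-\tfrac{99}{100}a\leq2n-a/2.\qedhere
\]
\end{proof}

\subsection{The global argument}

\begin{proof}[Proof of Theorem \ref{thm vanishing}]
We use the exact sequence
\[
H^i_Z(\overline X,\cF)\longrightarrow H^i_c(X,\cS)\longrightarrow H^i(\overline X\smallsetminus Z,\cF).
\]
By Lemma \ref{lem local}, the restriction to $Z$ of the Verdier dual of $\cF$ has stalks in degrees at least $a/2-2n$. The same bound holds for its cohomology on the proper variety $Z$. Dually, $H^i_Z(\overline X,\cF)=0$ for $i>2n-a/2$, and $a/2>c$.

Next we cover $\overline X\smallsetminus Z$. The locus $D_1\geq2x_1+\cdots+2x_a$ in $\Sym^{m_1}C_1$ is reached by $2a$ steps of the form $x+\Sym^{m-1}C_1\subset\Sym^mC_1$. Each step is the zero set of a section of the restriction of an ample bundle on $\Sym^{m_1}C_1$, namely the norm of $\cO(x)$. High powers of these sections lift to $\Sym^{m_1}C_1$. So the complement of the locus is a union of $2a$ affine open sets.

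On $\overline X$, this condition on $D_1$ together with $\zeta=0$ forces $w\in L$. A further $n-2a-c-1$ linear forms cut $L'$ out of $L$. Hence $\overline X\smallsetminus Z$ is covered by the preimages of $2a$ affine open subsets of $\Sym^{m_1}C_1$ and of $n-2a-c$ affine open subsets of $\PP^n$. This makes $n-c$ sets in all.

Consider an intersection of these sets which involves at least one of the second kind. It is proper over an affine open subset of $\PP^n$ or of $\PP^n\times\Sym^{m_1}C_1$. Since $X$ is quasi-finite over $\PP^n$, the direct image of $\cF$ is a sheaf with support of dimension at most $n$. By Artin vanishing there is no cohomology above degree $n$.

For the other intersections, we bound the fibers of $f:X\to\Sym^{m_1}C_1$. If $(s,D)\in X$, then every point of $D_1$ lying in $B$ is a common zero of $A$. So $D_1$ has at least $\varepsilon N/4$ points outside $B$. By (R2) they impose at least $\varepsilon N/(4K)\geq8a$ conditions on $W$, and the fibers of $f$ have dimension at most $n-8a$. The sheaf $R^jf_!\cS$ has support of dimension at most $n-j/2$, and it vanishes for $j>2(n-8a)$. By Artin vanishing, an intersection of sets of the first kind has no cohomology above degree $2n-8a$.

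The Mayer--Vietoris spectral sequence now gives $H^i(\overline X\smallsetminus Z,\cF)=0$ for
\[
i>\max\big(n+(n-c-1),\ (2n-8a)+(2a-1)\big)=2n-c-1.\qedhere
\]
\end{proof}

\section{First moments of factorization statistics}
\label{sec moments}

To keep $q$ fixed we need Betti numbers which grow only exponentially.

\begin{lemma}
\label{lem betti}
For every affine subspace $A$,
\[
\sum_\mm\sum_i\dim H^i_c(X^\sfr_\mm(A),\cS)\leq2^{O(kN)}.
\]
\end{lemma}

\begin{proof}
Work over $\Fbar$. Choose a line bundle $\mathcal M$ of degree $6N$ on each component, with sections $w_1,w_2$ having no common zero. Let $J$ be the rank two bundle of first order jets of $\cL$, and let $js$ be the jet of $s$. Consider the equations, for $i=1,2$,
\[
\lambda_i(js)=w_i,\qquad f_1w_2-f_2w_1=s\,u_0,\qquad f_i(f_i-w_i)=s\,u_i,
\]
in the unknowns $s\in A$, $\lambda_i\in H^0(J^\vee\otimes\mathcal M)$, $f_i\in H^0(\mathcal M)$, and $u_0,u_1,u_2\in H^0(\mathcal M^2\otimes\cL^{-1})$. They define a variety $Y\subseteq\mathbb A^r$ by equations of degree at most $2$, with $r=O(kN)$.

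The first equations force $js$ to vanish nowhere, which means that $s$ is squarefree. For such $s$, their solutions form an affine space of constant dimension, because $H^1(\mathcal M\otimes\det J^{-1})=0$. The other equations say that $f_i=ew_i$ on $\dv s$ for an idempotent $e$, that is, for a subdivisor $D$. Since $H^1(\mathcal M\otimes\cL^{-1})=0$, the lifts $f_i$ again form an affine space of constant dimension, and they determine the $u_i$. So $Y$ is an iterated affine bundle over $\bigsqcup_\mm X^\sfr_\mm(A)$, which is finite \'etale over the squarefree locus in $A$. In particular $Y$ is smooth of pure dimension, and it suffices to bound the total Betti number $b(Y,\cS)$.

We follow \cite{Katz2}. For a general affine hyperplane $H$, restriction to $Y\cap H$ is injective on $H^i(Y,\cS)$ for $i<\dim Y$ \cite[Cor. 3.4.1]{Katz1}. With Artin vanishing, this gives
\[
b(Y,\cS)\leq|\chi(Y,\cS)|+2b(Y\cap H,\cS).
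\]
As $\cS$ has order prime to $p$, we have $\chi(Y,\cS)=\chi(Y)$ \cite{Illusie}. By \cite[\S1.1]{WZ}, a subvariety of $\mathbb A^r$ defined in degree at most $d$ has total compactly supported Betti number less than $3(24d+12)^r$. Induction on the dimension gives $b(Y,\cS)\leq2^{r+1}\cdot3\cdot60^r$.
\end{proof}

From now on, $\delta$ denotes a positive constant which depends only on $k,\varepsilon,\eta$ and may decrease from line to line. Since $q\geq p\geq c_0$, a factor $2^{O(kN)}$ may be absorbed into $q^{-\delta N}$. We may assume $\varepsilon\leq1$.

\begin{proof}[Proof of Theorem \ref{thm chowla}]
By Lemma \ref{lem regular}, the direction space of $A$ contains a regular subspace $W$ defined over $\FF_q$. Split $A$ into cosets of $W$. A relation holding on a coset holds on $W$, and there are fewer than $\nu$ such relations from $C_1$. So the cosets satisfying one of them contribute at most $\nu\max_\rho|A_\rho|$.

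For any other coset $A'$, take $\mm=(N_1,\ldots,N_k)$. The base divisor of $W$ on $C_1$ has degree at most $N_1+1-\varepsilon N/2$, so Theorem \ref{thm vanishing} applies. The trace formula, Deligne's weight bound \cite{Deligne}, and Lemma \ref{lem betti} give
\[
\Big|\sum_{s\in A'}\mu(s_1)\cdots\mu(s_k)\Big|\leq2^{O(kN)}q^{n-c/2}\leq q^{-\delta N}|A'|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm inverse}]
Let $k=1$. The ratio of two nonzero sections satisfying $(\Gamma,h)$ lies in the field of $f\in\FF_q(C)$ with $f(x)=f(z)$ on $\Gamma$. This is a proper subfield, as $\Gamma$ is not the diagonal. Take $C=\PP^1$ and $\cL=\cO(N)$, and apply Theorem \ref{thm chowla} and L\"uroth's theorem.
\end{proof}

\begin{prop}
\label{prop nondeg}
If $A$ is $(\varepsilon,\eta)$-nondegenerate and some $m_j>\varepsilon N$, then $H^i_c(X_\mm(A),\cS)$ and $H^i_c(X^\sfr_\mm(A),\cS)$ vanish for $i>2\dim A-\delta N$.
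\end{prop}

\begin{proof}
Renumber so that $j=1$, and choose a regular $W$ as before. Discard the cosets of $W$ which satisfy a relation from $C_1$ or have at least $\varepsilon N/2$ distinct common zeros on $C_1$. Such relations hold on $W$, and such zeros lie in $B$, so there are finitely many possibilities. The discarded cosets thus form a finite union of subspaces of codimension at least $\eta N$. Its preimage has no cohomology above degree $2\dim A-2\eta N$. On the complement, apply Theorem \ref{thm vanishing} to the fibers over the $\Fbar$-points of $A/W$, and use the Leray spectral sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm moments}]
The sum in (1) is the sum of the trace function of $\cS$ over $X^\sfr_\mm(A)(\FF_q)$. So (1) follows from Proposition \ref{prop nondeg}, Lemma \ref{lem betti}, and Deligne's bound. Part (2) follows from (1) and the identity
\begin{equation}
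\label{eqn mangoldt}
N_1\cdots N_k\,\pi(A)=\sum_\mm\ \sum_{s\in A^\sfr}\ \prod_j(-1)^{m_j+1}m_j\,\chi_{m_j}(s_j).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm primes}]
The hypotheses persist over every algebraically closed extension of $\Fbar$. Put $\varepsilon'=\varepsilon/(2k)$. The space $A$ has rank at least $\lfloor\varepsilon N\rfloor$ on each component. Evaluating a relation at $\lfloor\varepsilon N/2\rfloor$ general points of $\Gamma$ gives independent conditions. Hence $A$ is $(\varepsilon',\varepsilon'/2)$-nondegenerate.

Let $d=\dim A$. We first count over $\FF_Q$, where $Q=q^r$, allowing implied constants to depend on everything except $r$. Let $\pi_r$ be the count $\pi(A)$ taken over $\FF_Q$. By the Riemann hypothesis for curves,
\begin{equation}
\label{eqn zeta}
\sum_ma_{j,m}(r)T^m:=\sum_D\mu(D)\Big(\frac TQ\Big)^{\deg D}=\frac{(1-T)(1-T/Q)}{\prod_i(1-\omega_i^rT)}.
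\end{equation}
Here $D$ runs over effective divisors on $C_j\smallsetminus S$ over $\FF_Q$, and there are at most $3N$ numbers $\omega_i$, each with $|\omega_i|\leq q^{-1/2}$. Put
\[
\mathfrak T_j(r)=-\sum_{m\leq\varepsilon'N}m\,a_{j,m}(r).
\]

Expand $\sum_s\prod_j\Lambda_N(s_j)$, over the $s\in A(\FF_Q)$ with all $s_j\neq0$, into sums over the varieties $X_\mm(A)$. The terms with some $m_j>\varepsilon'N$ are $O(Q^{d-\delta N})$ by Proposition \ref{prop nondeg}. In the other terms $\deg D\leq\varepsilon N/2$. Exactly $Q^{d-\deg D}$ sections vanish on such a reduced $D$ if it avoids $S$, and none do otherwise. Sections with some $s_j=0$ account for $O(Q^{d+1-\varepsilon N/2})$ pairs $(s,D)$. So the sum equals $Q^d\prod_j\mathfrak T_j(r)+O(Q^{d-\delta N})$.

Proper prime powers contribute $O(Q^{d-\delta N})$ to this sum. To see this, take a generic point $s$ of a component of the locus where $s_j\neq0$ has no simple zero. If $s_j$ has more than $\varepsilon N/2$ distinct zeros, then the codimension is at least $\lfloor\varepsilon N/2\rfloor-kN/p$ by Lemma \ref{lem tangent}. Otherwise $s_j$ depends on at most $\varepsilon N/2+1$ parameters, and the codimension is at least $\varepsilon N/2-2$. We conclude that
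\[
\Delta_r:=N_1\cdots N_k\,\pi_r-Q^d\prod_j\mathfrak T_j(r)=O(Q^{d-\delta N}).
\]

Now we make the constant uniform. By \eqref{eqn mangoldt}, Lemma \ref{lem betti}, and \eqref{eqn zeta}, we can write $\Delta_r=\sum_\omega n_\omega\omega^r$ with distinct complex numbers $\omega$ and nonzero integers $n_\omega$ satisfying $\sum|n_\omega|\leq2^{O(kN)}$. The estimate for all $r$ forces every $|\omega|\leq q^{d-\delta N}$. Hence $|\Delta_1|\leq2^{O(kN)}q^{d-\delta N}$.

Finally, $\mathfrak S_j$ is minus the derivative of \eqref{eqn zeta} at $T=1$, for $r=1$. So $2^{-O(N)}\leq\mathfrak S_j\leq2^{O(N)}$. Also $|a_{j,m}(1)|\leq2^{3N+m+2}q^{-(m-1)/2}$, which gives $|\mathfrak T_j(1)-\mathfrak S_j|\leq q^{-\delta N}$. The theorem follows.
\end{proof}

\subsection{Examples}
\label{sec examples}

\begin{proof}[Proof of Corollary \ref{cor canonical}]
Apply Theorem \ref{thm chowla} with $k=1$, $A=H^0(C,\Omega^1)$, and $N=2g-2$. If $\dim A_\rho\geq2$, then the ratios of its elements generate a proper subfield of $\FF_q(C)$, which has index at least $3$ by hypothesis. The moving part of $A_\rho$ is then pulled back from a linear system of degree at most $(2g-2)/3$. So $\dim A_\rho\leq(2g+1)/3$.
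\end{proof}

\begin{proof}[Proof of Corollary \ref{cor primes}]
(1) Take $k$ copies of $\PP^1$ with $N_j=N-j+1$. Let $A$ consist of the tuples $(f,f',\ldots,f^{(k-1)})$ with $f$ monic of degree $N$, and let $S$ consist of the points at infinity. By Hermite interpolation, any $\lfloor N/k\rfloor$ distinct points outside $S$ impose independent conditions. Theorem \ref{thm primes} applies, with every $\mathfrak S_j=1$.

(2) By Riemann--Roch, a divisor of degree less than the gonality imposes independent conditions on $H^0(C,\Omega^1)$. Apply Theorem \ref{thm primes} with $S$ empty and divide by $q-1$.
\end{proof}

We end by showing that Theorem \ref{thm inverse} fails for odd $p\leq1/\varepsilon$. Let $A$ consist of the polynomials
\[
f=G(t^{2p})+tH(t^{2p}),\qquad\deg G\leq d,\quad H\text{ monic of degree } d.
\]
Then $N=2pd+1$ and $\dim A=2d+1\geq N/p$. Since $f'=H(t^{2p})$, the resultant of $f'$ and $f$ is the square $\mathrm{Res}(H,G)^{2p}$. So $\mu$ is constant on the squarefree elements, which form a proportion $1-1/q$ of $A$.

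Suppose that $A\cap h\,\FF_q(\phi)$ had codimension less than $d/2$. Its direction space would contain a space of polynomials $G(t^{2p})$ of dimension greater than $d/2+1$, whose ratios generate $\FF_q(t^{2p})$. Any element of the intersection would then give $t\in\FF_q(\phi)$, which is impossible. Thus the right side of Theorem \ref{thm inverse} is $o(|A|)$ as $d\to\infty$, while the left side is $(1-1/q)|A|$. We do not know the full list of obstructions in small characteristic.

\end{document}
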